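# Widom τ-functions for twisted loop groups and the Kyiv formula for all simple gauge groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bertola, Del Monte and Harnad showed that the Widom τ-function of an orthogonal loop is the square of a Fredholm Pfaffian. We determine the maximal holomorphic root of the Widom τ-function on every twisted or untwisted simple loop group, and give its combinatorial expansion. For the Riemann–Hilbert problem of the non-autonomous Toda system we evaluate this expansion: it is a Fourier series of Nekrasov partition functions. This proves the Kyiv formula proposed by Bonelli, Globlek and Tanzini for every simple gauge group, including the exceptional and non-simply-laced ones. It also shows that the self-dual instanton series of pure gauge theory is entire in the coupling.

## 1. Introduction

In [CGL], τ-functions of Riemann–Hilbert problems on a circle were identified with Widom constants $\tau_W$. For orthogonal loops admitting a direct factorization, [BDH, Theorems 4.2, 4.3] showed that $\tau_W=\tau_O^2$, where $\tau_O$ is a sum of products of finite Pfaffians. That paper left open the case of twisted loop groups, and the evaluation of the expansion for isomonodromic problems, where an orthogonal Kyiv formula was expected.

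In this work we extend the root and its expansion to all simple loop groups, and evaluate the expansion for the non-autonomous Toda system.

Section 2 proves that $\tau_W=\tau^k$ on the whole loop group, with an explicit exponent $k$ that cannot be increased (Theorem 2.1). The identity of [BDH] is the case of the vector representation of $\mathrm{Spin}(N)$. The role of the Dynkin index here is well known. Closely related statements appear in [LS] for determinant line bundles, in [PP] for unitary loops and in [CW] for Drinfeld–Sokolov τ-functions. Theorem 2.1 is an analytic version of these, valid for every twisting.

The main new result is the Kyiv formula, Theorem 3.1. For $SU(2)$ it was conjectured in [GIL] and has several proofs, such as [GL]. See [GGH, §2.3] for its status for $SU(N)$. For a general group it was proposed in [BGT1, BGT2] and checked there at low instanton number. I know of no earlier proof outside type $A$. For convergence of the instanton series with unitary gauge groups, see [ABT, LF].

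The proof compares poles. Section 4 shows that the coefficients of the τ-function obey a pole cancellation rule that determines them. Section 5 proves a residue formula for the Nekrasov function of any simple group (Proposition 5.2) and deduces the same rule from it. For $SU(N)$ the residue formula, which generalizes Zamolodchikov's recursion, is due to Sysoeva and Bykov [SB]. Section 6 gives examples.

Several ideas are borrowed. Solving Toda systems by matrix elements goes back to Kostant [Ko]. The finite-dimensional analogue of the element $B(\xi)$ below was related to equivariant multiplicities in [BKK]. Cancellation of poles in the $SU(N)$ Kyiv series is noted in [GGH]. Our residue computation combines the factorization of [BFG] with a localization argument in the style of Givental [Gi].

## 2. Twisted loop groups and the maximal root of the Widom τ-function

Let $K$ be a simply connected simple complex Lie group and $\vartheta$ an automorphism of finite order $m$. Let $L_\vartheta K$ be the group of loops with
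$$J(e^{2\pi \mathrm i/m}z)=\vartheta J(z),\qquad \sum_n(1+|n|)\|J_n\|<\infty,$$
where $J_n$ are the Fourier coefficients in a faithful representation. It is a connected Banach Lie group.

Its polynomial loop algebra is the derived algebra of an affine Kac–Moody algebra $\mathfrak l$, modulo the centre. The Chevalley generators are
$$e_i=z^{n_i}E_i,\qquad f_i=z^{-n_i}F_i,\qquad h_i=[e_i,f_i],\qquad 0\le i\le \ell,$$
with integers $n_i\ge0$ [Ka, §§8.3–8.6]. Let $v_i$ be the unit highest vector of the fundamental module $L(\Lambda_i)$. We write $X^T$ for the anti-involution $e_i\leftrightarrow f_i$, and $\langle\,,\rangle$ for the contravariant bilinear form. The component of weight $\mu$ of a vector $u$ is $u_\mu$.

Let $\rho:K\to SL(N)$ be a nontrivial representation. Split $L^2(S^1,\mathbb C^N)=\mathcal H_+\oplus\mathcal H_-$ into nonnegative and negative Fourier modes, with projections $\Pi_\pm$. Set
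$$\tau_W[J]=\det\nolimits_{\mathcal H_+}\big(\Pi_+\rho(J)^{-1}\Pi_+\rho(J)\big),\qquad k_i=n_i\operatorname{tr}\rho(E_i)\rho(F_i),\qquad k=\gcd(k_0,\dots,k_\ell).$$
For $\vartheta=1$, the integer $k$ is the Dynkin index of $\rho$.

**Theorem 2.1.**

1. *Let $\Psi_\pm\in L_\vartheta K$ extend holomorphically inside and outside the circle respectively, with $\Psi_+(0)=\Psi_-(\infty)=1$. If $n_i>0$, the series*
$$\tau_i=\sum_\mu\big\langle((\Psi_+^{-1})^Tv_i)_\mu,(\Psi_-v_i)_\mu\big\rangle \tag{2.1}$$
*converges absolutely.*
2. *There is a holomorphic function $\tau$ on all of $L_\vartheta K$, independent of $\rho$, such that $\tau_W=\tau^k$. If $J=\Psi_-^{-1}\Psi_+g$ with $g$ constant, then $\tau[J]=\prod_i\tau_i^{k_i/k}$.*
3. *$\tau_W$ has a holomorphic $n$-th root if and only if $n$ divides $k$.*

*Proof.* We omit $\rho$ from the notation. Consider the Hilbert–Schmidt operators
$$\mathsf a=\Psi_+\Pi_+\Psi_+^{-1}|_{\mathcal H_-},\qquad \mathsf d=\Psi_-\Pi_-\Psi_-^{-1}|_{\mathcal H_+}.$$
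By [CGL], $\tau_W[J]=\det(1-\mathsf{ad})$.

In the fermionic Fock space with vacuum $|0\rangle=\bigwedge\mathcal H_+$, the coordinates of $\Psi_-|0\rangle$ and $\langle0|\Psi_+^{-1}$ are the minors of $-\mathsf d$ and $\mathsf a$. The minor expansion (cf. [BDH, Proposition 4.1]) gives
$$\tau_W[J]=\langle0|\Psi_+^{-1}\Psi_-|0\rangle,\qquad \big\|\Psi_-|0\rangle\big\|^2=\det(1+\mathsf d^*\mathsf d).$$

Choose the Hermitian form on $\mathbb C^N$ so that $E_i^*=F_i$. The Fock space is then a unitary module. Its vacuum is killed by all $e_i$, and $h_i|0\rangle=k_i|0\rangle$. So the vacuum generates $L(\sum k_i\Lambda_i)$ and may be replaced by $\bigotimes_i v_i^{\otimes k_i}$. Hence
$$\prod_i\|\Psi_-v_i\|^{2k_i}=\det(1+\mathsf d^*\mathsf d).$$
Every factor is at least $1$, so each factor with $k_i>0$ is finite and locally bounded in $\Psi_-$. The same holds for $(\Psi_+^{-1})^T$. The Cauchy–Schwarz inequality now gives (1), the holomorphy of $\tau_i$ in $\Psi_\pm$, and $\tau_W=\prod\tau_i^{k_i}$.

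Where $\tau_W[J]\neq0$, the Toeplitz operator of $\rho(J)$ is invertible, being injective of index zero. So $\rho(J)$ has a factorization in $GL(N)$, depending holomorphically on $J$ [CG]. The two factors define a holomorphic map from $\mathbb P^1$ to the affine variety $GL(N)/\rho(K)$, which must be constant. Thus they take values in $\rho(K)$ and lift to $K$. By uniqueness they satisfy the twisting condition.

It follows that $\tau=\prod\tau_i^{k_i/k}$ is single-valued and holomorphic on $\{\tau_W\ne0\}$. Since $\tau^k=\tau_W$, it is locally bounded near the zero set, and it extends by Riemann's theorem. The exponents $k_i/k$ do not depend on $\rho$, because all trace forms are proportional. This proves (2).

Finally, for $n_i>0$ take $\Psi_-=e^{yf_i}$ and $\Psi_+=e^{-e_i}$. Then $\tau_W=(1+y)^{k_i}$, which proves (3). ∎

For the vector representation of $\mathrm{Spin}(N)$, $N\ge5$, we have $k=2$ and $\tau=\tau_O$. So the Pfaffian extends to loops with no factorization, and it has no further root. For $N=3$ we get $k=4$, as in [BDH, Theorem 7.2]. For the adjoint representation of $E_8$ we get $k=60$.

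## 3. The Toda Riemann–Hilbert problem and the Kyiv formula

Let $G$ be a simply connected simple group, the gauge group. We write $T$ for its maximal torus, $\mathfrak t=\operatorname{Lie}T$, $R$ for the roots, $\alpha_i$ for the simple roots, $\theta$ for the highest root and $W$ for the Weyl group. The coroot and coweight lattices are $Q^\vee\subset P^\vee$. Normalize the form on $\mathfrak t$ by $(\theta^\vee,\theta^\vee)=2$, and put $\nu^2=(\nu,\nu)$ and $r_\alpha=\frac12(\alpha^\vee,\alpha^\vee)$.

Let $\mathfrak l$ be the Langlands dual of the affine algebra of $G$:

| $G$ | $A_\ell,D_\ell,E_\ell$ | $B_\ell$ | $C_\ell$ | $F_4$ | $G_2$ |
|---|---|---|---|---|---|
| $\mathfrak l$ | $A_\ell^{(1)},D_\ell^{(1)},E_\ell^{(1)}$ | $A^{(2)}_{2\ell-1}$ | $D^{(2)}_{\ell+1}$ | $E_6^{(2)}$ | $D_4^{(3)}$ |

We realize it as in Section 2, with $\vartheta$ a diagram automorphism and $n_i=\delta_{i0}$. Its Cartan subalgebra and the dual are both identified with $\mathbb C\Lambda_0\oplus\mathfrak t\oplus\mathbb C\delta$, where $(\Lambda_0,\delta)=1$. The simple roots are $b_i=\alpha_i^\vee$ and $b_0=\delta-\theta^\vee$, and we put $r_i=\frac12(b_i,b_i)$. The real roots are $\beta=\alpha^\vee+nr_\alpha\delta$, with coroots $h_\beta$ satisfying $(\Lambda_0+\sigma)(h_\beta)=n+\alpha(\sigma)$.

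Call a node $i$ *special* if $i=0$ or the fundamental coweight $\omega_i$ is minuscule, and put $\omega_0=0$. For special $i$, the weights of $L(\Lambda_i)$ are
$$\mu_{\nu,d}=\Lambda_0+\nu-(\tfrac12\nu^2+d)\delta,\qquad \nu\in\omega_i+Q^\vee,\quad d\ge0, \tag{3.1}$$
with $\Lambda_i=\mu_{\omega_i,0}$ [Ka, §12.6].

Put $F=\sum r_if_i$. Let $\xi$ be a Cartan element with $(\xi,\beta)\ne0$ for all roots $\beta$. Solving height by height gives a unique element $B(\xi)$ of the completed negative unipotent group $\hat N_-$ with
$$\operatorname{Ad}B(\xi)\,(\xi+F)=\xi. \tag{3.2}$$
Its coefficients are rational in $\xi$, with poles only where some $(\xi,\beta)$ vanishes.

Now take $\xi=\Lambda_0-\sigma$, where $\alpha(\sigma)\notin\mathbb Z$ for all $\alpha\in R$. Then (3.2) reads
$$z\partial_zB=B\,(F(z)-\sigma)+\sigma B.$$
This equation has a regular singular point at $\infty$. So the formal solution converges, and $B$ is holomorphic on $\mathbb P^1\setminus\{0\}$. The same argument applies to $B(-\xi)$.

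Let $\mathsf G$ be the Barnes function, and set
$$\phi(x)=\frac{\Gamma(-x)}{\Gamma(1+x)},\qquad C(\sigma)=\prod_{\alpha\in R}\frac1{\mathsf G(1+\alpha(\sigma))}.$$
For $\eta\in\mathfrak t$ and $\log t\in\mathbb C$, define a character of the root lattice of $\mathfrak l$ by
$$\chi(\gamma)=t^{(\xi,\gamma)}e^{(\eta,\nu)}\prod_{\alpha>0}\phi(\alpha(\sigma))^{\alpha(\nu)},\qquad \gamma=n\delta-\nu.$$
The jump matrix is $J=\Psi_-^{-1}\Psi_+$. Here $\Psi_+^{-1}=B(-\xi)^T$, and $\Psi_-$ is obtained from $B(\xi)$ by $f_i\mapsto\chi(b_i)f_i$. Define $\tau_0,\dots,\tau_\ell$ by (2.1).

Finally, let $Z_d(\sigma)$ be the $d$-instanton Nekrasov coefficient of pure $G$ gauge theory at $(\epsilon_1,\epsilon_2)=(1,-1)$. It is the equivariant volume of the Uhlenbeck space, recalled in Section 5.

**Theorem 3.1.** *Let $G$ be any simply connected simple group, and suppose $\alpha(\sigma)\notin\mathbb Z$ for all $\alpha\in R$.*

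1. *The series $\tau_i$ converge for all $\eta$ and $\log t$, and $\tau_W[J]=\tau_0^k$. With a dot denoting $t\partial_t$,*
$$\tau_i\ddot\tau_i-\dot\tau_i^2=-r_i^2\,\chi(b_i)\prod_{j\ne i}\tau_j^{-b_i(h_j)}. \tag{3.3}$$
2. *For every special node $i$,*
$$e^{(\eta,\omega_i)}t^{\frac12(\sigma+\omega_i)^2}C(\sigma+\omega_i)\,\tau_i=\sum_{\nu\in\omega_i+Q^\vee}e^{(\eta,\nu)}\,t^{\frac12(\sigma+\nu)^2}C(\sigma+\nu)\sum_{d\ge0}Z_d(\sigma+\nu)\,t^d. \tag{3.4}$$
*The double series converges absolutely. In particular, $\sum_dZ_d(\sigma)t^d$ is entire in $t$.*

After rescaling $t$ and multiplying each $\tau_i$ by a constant and a power of $t$, (3.3) is the non-autonomous Toda system of [BGT2, §3]. That system describes isomonodromic deformations with two irregular singular points. Formula (3.4) is the expansion proposed there.

*Proof of (1).* Consider the principal realization of $\mathfrak l$, in which every $n_i=1$. There (3.2) is again an equation with a regular singular point at $\infty$, and $B(\infty)=1$. So Theorem 2.1(1) gives the absolute convergence of every $\tau_i$.

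In the original realization, the constants $\Psi_+(0)$ and $\Psi_-(\infty)$ fix $v_0$. Also $\tau_W$ is unchanged when $J$ is multiplied by constants. Hence $\tau_W[J]=\tau_0^k$ by Theorem 2.1(2).

Let $\hat\chi$ act on the weight space $\Lambda_i-\gamma$ of $L(\Lambda_i)$ by $\chi(\gamma)$, and put
$$M(w,w')=\langle B(-\xi)w,\hat\chi B(\xi)w'\rangle,\qquad\lambda=(\xi,\Lambda_i).$$
Since $\xi B(\pm\xi)=B(\pm\xi)(\xi\pm F)$, we have
$$\dot M(w,w')=M\big(w,(\lambda-\xi-F)w'\big)=M\big((\lambda-\xi+F)w,w'\big).$$
With $v=v_i$ and $v'=f_iv_i$, this gives
$$\tau_i=M(v,v),\qquad\dot\tau_i=-r_iM(v,v')=r_iM(v',v),\qquad\ddot\tau_i=-r_i^2M(v',v').$$
So the left side of (3.3) is $-r_i^2$ times the matrix element of the unit vector $(v\otimes v'-v'\otimes v)/\sqrt2$. This is a highest weight vector of weight
$$2\Lambda_i-b_i\equiv-\sum_{j\ne i}b_i(h_j)\Lambda_j \pmod{\mathbb C\delta}.$$
Its matrix element is therefore $\chi(b_i)\prod_{j\ne i}\tau_j^{-b_i(h_j)}$. ∎

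Part (2) is proved in the next two sections.

## 4. The combinatorial expansion

### 4.1 Weyl symmetry

Fix a special node, with highest weight $\Lambda$ and highest vector $v$. Put $u(\xi)=B(\xi)v$. The component of weight $\Lambda-\gamma$ is homogeneous in $\xi$ of degree $-\operatorname{ht}\gamma$. So the corresponding τ-function is
$$\sum_\mu\chi(\Lambda-\mu)\,Y_\mu(\xi),\qquad Y_\mu(\xi)=(-1)^{\operatorname{ht}(\Lambda-\mu)}\langle u_\mu(\xi),u_\mu(\xi)\rangle. \tag{4.1}$$
Write $Y_d(\sigma)=Y_{\Lambda_0-d\delta}(\Lambda_0-\sigma)$ and
$$N_\nu(\sigma)=C(\sigma)\prod_{\alpha>0}\phi(\alpha(\sigma))^{\alpha(\nu)}.$$

**Lemma 4.1.** *Each $Y_d$ is $W$-invariant, and for all $\nu\in P^\vee$,*
$$N_\nu(\sigma)\,Y_{\mu_{\nu,d}}(\Lambda_0-\sigma)=C(\sigma+\nu)\,Y_d(\sigma+\nu). \tag{4.2}$$

*Proof.* Fix $i$, let $\xi$ be generic, and put $x=\xi(h_i)$. Let $U_i\subset\hat N_-$ be the normal subgroup corresponding to the negative roots other than $-b_i$. Equation (3.2) gives $B(\xi)\equiv e^{-f_i/x}$ modulo $U_i$. A direct computation gives
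$$\operatorname{Ad}(e^{xe_i})(s_i\xi+F)=\xi+F.$$

The element $n(x)=e^{-f_i/x}e^{xe_i}e^{-f_i/x}=x^{h_i}n(1)$ represents $s_i$ and normalizes $U_i$. So $n(x)^{-1}B(\xi)e^{xe_i}$ lies in $\hat N_-$ and conjugates $s_i\xi+F$ to $s_i\xi$. It therefore equals $B(s_i\xi)$, and $u(s_i\xi)=n(x)^{-1}u(\xi)$. Since $n(1)$ preserves $\langle\,,\rangle$,
$$Y_{s_i\mu}(s_i\xi)=(-x^2)^{-\mu(h_i)}Y_\mu(\xi).$$
In particular, $Y_d$ is $W$-invariant.

Diagram automorphisms preserve $F$. Hence, for $w$ in the extended affine Weyl group,
$$Y_{w\mu}(w\xi)=Y_\mu(\xi)\prod_{\beta>0,\ w\beta<0}\big(-\xi(h_\beta)^2\big)^{-\mu(h_\beta)}.$$
Take $w$ to be translation by $\nu$, with $\mu=\Lambda_0-d\delta$ and $\xi=\Lambda_0-\sigma-\nu$. This translation sends $\alpha^\vee+nr_\alpha\delta$ to $\alpha^\vee+(n-\alpha(\nu))r_\alpha\delta$.

For $\alpha>0$ put $y=\alpha(\sigma)$ and $m=\alpha(\nu)$. The pair $\pm\alpha$ contributes
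$$\prod_{n=1}^{m-1}\big(-(y+m-n)^2\big)^{-n}\quad(m\ge0),\qquad \prod_{n=1}^{|m|}\big(-(y+m+n)^2\big)^{-n}\quad(m<0).$$
Let $g(y)=1/(\mathsf G(1+y)\mathsf G(1-y))$. Then
$$g(y+1)=\phi(y)g(y),\qquad \phi(y+1)=-\phi(y)/(y+1)^2.$$
So both products equal $g(y+m)/(g(y)\phi(y)^m)$, which proves (4.2). ∎

Substitute (3.1) and (4.2) in (4.1), and use $N_{\omega_i}(\sigma)=C(\sigma+\omega_i)$. The result is exactly (3.4), with $Y_d$ in place of $Z_d$. **It remains to prove that $Y_d=Z_d$.**

### 4.2 Cancellation of poles

**Definition.** Let $(X_d)_{d\in\mathbb Z}$ be rational functions on $\mathfrak t$, with $X_0=1$ and $X_d=0$ for $d<0$. The family is *admissible* if the following hold.

- **(a)** All poles lie on hyperplanes $\alpha(\sigma)=m$, with $\alpha\in R$ and $m\in\mathbb Z$.
- **(b)** For $d\ge1$, $X_d$ tends to zero along generic rays.
- **(c)** For $\alpha\in R$ and integers $m$, $d$ and $l\ge0$, put $x=\alpha(\sigma)-m$ and $d_k=d-r_\alpha k(k+m)$. Then the finite sum
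$$\sum_{k\in\mathbb Z}(kx)^l\,(CX_{d_k})(\sigma+k\alpha^\vee) \tag{4.3}$$
is regular at generic points of $x=0$.

**Lemma 4.2.** *There is at most one admissible family.*

*Proof.* Suppose two families first differ at $d$, with difference $\Delta$. Consider a hyperplane $\alpha(\sigma)=m$. Replacing $\alpha$ by $-\alpha$ if necessary, assume $m\ge0$.

By (c), the sum (4.3) stays regular when $(kx)^l$ is replaced by $\prod_{n=1}^m(kx+nx)$. Subtract the sums for the two families. The terms with $k>0$ or $k<-m$ cancel, since there $d_k<d$. The terms with $-m\le k\le-1$ vanish. So $x^mC\Delta$ is regular.

Since $C$ has a pole of order exactly $m$ along $x=0$, the function $\Delta$ is regular there. By (a) it is a polynomial, and by (b) it is zero. ∎

**Proposition 4.3.** *The family $(Y_d)$ is admissible.*

*Proof.* Property (a) follows from the location of the poles of $B$.

For (b), the weight components of $B$ satisfy
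$$-(\xi,\gamma)B_\gamma=\sum_ir_iB_{\gamma-b_i}f_i.$$
So $B_{d\delta}$ is a sum of terms with constant numerators and denominators $\prod_n(\xi,\gamma_n)$, where $\gamma_1$ is a simple root. Each factor is a nonzero constant or a nonconstant affine function of $\sigma$. The first factor is nonconstant, which proves (b).

For (c), we may assume by $W$-invariance that $\alpha=\alpha_i$ is simple. Choose $\nu\in P^\vee$ with $\alpha(\nu)=m$, and replace $\sigma$ by $\sigma+\nu$. Now $x=\alpha(\sigma)$ and $\xi(h_i)=-x$. With $\mu=\mu_{\nu,d}$, Lemma 4.1 turns (4.3) into
$$\sum_k(kx)^l\,N_{\nu+k\alpha^\vee}\,Y_{\mu+kb_i}.$$

Near a generic point of $x=0$ we can write $N_{\nu+k\alpha^\vee}=A\,V^kx^{-m-2k}$, where $A$ is regular and
$$V=x^2\prod_{\gamma>0}\phi(\gamma(\sigma))^{\gamma(\alpha^\vee)}.$$
We have $V=1$ on $x=0$. Indeed $x\phi(x)\to-1$, and the factors of the other positive roots cancel in pairs $\gamma,s_i\gamma$.

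Next write $B(\xi)=e^{f_i/x}B'$ with $B'\in U_i$. Then $\operatorname{Ad}B'(\xi+F)=\xi+r_if_i$. This is solved recursively by inverting $\operatorname{ad}(\xi+r_if_i)$ on finite-dimensional pieces of $\operatorname{Lie}U_i$. The eigenvalues are $-(\xi,\beta)$ with $\beta>0$ and $\beta\ne b_i$. So $B'$ is regular at generic points of $x=0$.

Let $u'$ be the projection of $B'v$ to the weights $\mu+\mathbb Zb_i$. These weight spaces form a finite-dimensional $\mathfrak{sl}_2$-module. Introduce a parameter $s$, and put $p=(Ve^{sx})^{1/2}=1+O(x)$. Then
$$\sum_ke^{skx}N_{\nu+k\alpha^\vee}Y_{\mu+kb_i}=\text{const}\cdot Ap^{-m}\,\big\langle u',\,e^{e_i/x}(\mathrm ip/x)^{h_i}e^{f_i/x}u'\big\rangle.$$
The element of $SL(2)$ appearing here is
$$\mathrm i\begin{pmatrix}(p-p^{-1})/x&-p^{-1}\\-p^{-1}&-xp^{-1}\end{pmatrix},$$
which is holomorphic at $x=0$. Differentiating $l$ times in $s$ at $s=0$ proves (c). ∎

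## 5. Instanton partition functions

### 5.1 Uhlenbeck spaces and the location of poles

Let $\mathrm{Bun}^d$ be the space of $G$-bundles on $\mathbb P^1\times\mathbb P^1$ with second Chern class $d$, framed along $L_1=\{z_1=\infty\}$ and $L_2=\{z_2=\infty\}$. We use the following facts from [BFG, §§3–7], with all schemes reduced.

- $\mathrm{Bun}^d$ is smooth of dimension $2dh^\vee$, where $h^\vee$ is the dual Coxeter number. It is dense in the affine Uhlenbeck space $\mathcal U^d=\bigsqcup_n\mathrm{Bun}^{d-n}\times\operatorname{Sym}^n\mathbb A^2$.
- A faithful representation $G\subset SL(N)$ embeds $\mathcal U^d$ as a closed subvariety of an Uhlenbeck space of $SL(N)$. It multiplies Chern classes and zero-cycles by its Dynkin index.
- The Gieseker space of framed torsion-free sheaves maps properly to the latter space, by $E\mapsto(E^{\vee\vee},\text{cycle of }E^{\vee\vee}/E)$.

Let $\mathcal X^d$ be the closure of $\mathrm{Bun}^d$ in the Gieseker space. The map $\pi:\mathcal X^d\to\mathcal U^d$ is proper and birational.

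A framed bundle is trivial on all lines near $L_1$ or $L_2$. Extending the framing constantly along these lines gives canonical frames $\mathsf s_1$ near $L_1$ and $\mathsf s_2$ near $L_2$. Write $\mathsf s_1=\mathsf s_2f$. Then $f=1$ on $L_1\cup L_2$, and $f$ determines the bundle by Hartogs' theorem.

The torus $\mathbb T=T\times(\mathbb C^*)^2$ acts by $f\mapsto gf(t_1z_1,t_2z_2)g^{-1}$. Let $(a,\epsilon_1,\epsilon_2)$ be coordinates on its Lie algebra. As $t_1,t_2\to\infty$, the space $\mathcal U^d$ contracts to its unique fixed point $o$. The Nekrasov coefficient $Z_d(a,\epsilon_1,\epsilon_2)=\int_{\mathcal U^d}1$ is defined by
$$[\mathcal U^d]=Z_d\,[o]$$
in localized equivariant Borel–Moore homology (cf. [BFN, §1]). It is rational, $W$-invariant and homogeneous of degree $-2dh^\vee$. We put $Z_d(\sigma)=Z_d(\sigma,1,-1)$.

We also use the localization theorem. For a subtorus $\mathbb T'$, push-forward from the $\mathbb T'$-fixed locus is an isomorphism after inverting the linear forms that do not vanish identically on $\operatorname{Lie}\mathbb T'$.

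**Lemma 5.1.** *The only possible poles of $Z_d$ are $\epsilon_1=0$ and $\epsilon_2=0$, of order at most $d$, and the hyperplanes $\alpha(a)=i\epsilon_1+j\epsilon_2$ with $\alpha\in R$ and $i,j\ge1$.*

*Proof.* Let $w$ be a nonzero character of $\mathbb T$, and $\mathbb T'$ the identity component of its kernel. There is no pole along $w=0$ unless $\mathbb T'$ fixes a point other than $o$.

Suppose $T\subset\mathbb T'$. A fixed bundle then reduces to $T$, and so is trivial. A fixed zero-cycle is supported at the origin unless $w$ is proportional to $\epsilon_1$ or $\epsilon_2$. In those cases the fixed locus is $\operatorname{Sym}^d\mathbb A^1\cong\mathbb A^d$, so the pole has order at most $d$.

Otherwise all fixed zero-cycles are supported at the origin. The coefficient of $z_1^{-i}z_2^{-j}$ in $\log f$, where $i,j\ge1$, has components of weights $\gamma(a)-i\epsilon_1-j\epsilon_2$ with $\gamma\in R\cup\{0\}$. At most one of all these weights is proportional to $w$. So a nontrivial fixed bundle has
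$$f=\exp(cE_\alpha z_1^{-i}z_2^{-j}),\qquad c\neq0, \tag{5.1}$$
and $w$ is proportional to $\alpha(a)-i\epsilon_1-j\epsilon_2$. ∎

### 5.2 The residue formula

For $\alpha\in R$ and $i,j\ge1$, put
$$w=\alpha(a)-i\epsilon_1-j\epsilon_2,\qquad a'=a-j\epsilon_2\alpha^\vee,\qquad d_0=r_\alpha ij.$$
Consider the linear forms
$$\gamma(a)-p\epsilon_1-q\epsilon_2,\qquad \gamma\in R,\quad n=\gamma(\alpha^\vee)>0,\quad 1\le p\le ni,\quad 1\le q\le nj. \tag{5.2}$$
One of them is $w$. Let $P$ be the product of the others.

**Proposition 5.2.** *The difference*
$$Z_d(a,\epsilon_1,\epsilon_2)-\frac{Z_{d-d_0}(a',\epsilon_1,\epsilon_2)}{wP}$$
*is regular at generic points of $w=0$. Here $Z_n=0$ for $n<0$.*

*Proof.* Let $\mathbb T'$ be the identity component of $\ker w$.

*Step 1: the fixed bundles.* Put $\zeta=cz_1^{-i}$. The function (5.1) defines a bundle $\mathcal F_c$ away from the origin. Working in the root subgroup $SL(2)$, we extend it across the origin by the frame
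$$\mathsf s_0=\mathsf s_1\begin{pmatrix}0&-\zeta\\ \zeta^{-1}&z_2^j\end{pmatrix}=\mathsf s_2\,z_2^{-j\alpha^\vee}\begin{pmatrix}1&0\\ \zeta^{-1}z_2^{-j}&1\end{pmatrix}. \tag{5.3}$$
Thus $\mathbb T'$ acts on the fibre at the origin through $a'$.

The tangent space at $\mathcal F_c$ is $H^1(\operatorname{ad}\mathcal F_c(-L_1-L_2))$, and $H^0=H^2=0$. Apply the Atiyah–Bott formula and subtract the same formula for the trivial bundle, which has no cohomology. The three fixed points at infinity cancel. So the character of the tangent space is
$$\frac{\sum_{\gamma\in R}(e^{\gamma(a)}-e^{\gamma(a')})}{(1-e^{\epsilon_1})(1-e^{\epsilon_2})}.$$

On $w=0$, a pair $\gamma,s_\alpha\gamma$ with $n=\gamma(\alpha^\vee)>0$ contributes
$$e^{\gamma(a)}(1-e^{-ni\epsilon_1})(1-e^{-nj\epsilon_2})$$
to the numerator. Hence the tangent weights are (5.2). Their number is $2h^\vee r_\alpha ij$, so $\mathcal F_c\in\mathrm{Bun}^{d_0}$. The curve $\mathcal C=\{\mathcal F_c\}_{c\neq0}$ is the fixed locus in $\mathrm{Bun}^{d_0}$, and its normal Euler class is $P$.

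If $d<d_0$, only $o$ is fixed and there is no pole. Otherwise, identify $\mathcal C$ with a curve in $\mathcal U^d$ by adding $d-d_0$ times the origin. The fixed locus in $\mathcal U^d$ is then $\bar{\mathcal C}=\mathcal C\cup\{o\}$. It is equivariantly homeomorphic to the $c$-line, which has weight $w$. Localization gives
$$[\mathcal U^d]=\psi\,[\bar{\mathcal C}],\qquad Z_d=\psi/w,$$
with $\psi$ regular at generic points of $w=0$. We must compute $\psi$ on $w=0$.

*Step 2: a local product structure.* For a framed sheaf $E$, let $\tilde E$ be its modification along $L_2$ in which $\mathsf s_2z_2^{-j\alpha^\vee}$ is declared to be a frame. This sheaf is framed along $L_2$, and its restriction to $L_1$ is identified with a fixed bundle. The operation is invertible. By (5.3), $\tilde{\mathcal F}_c$ is trivial on every line $z_1=\text{const}\ne\infty$.

Let $\Omega$ be the open set of sheaves $E$ for which $\tilde E$ is locally free and trivial along all lines $z_1=\text{const}$ with $|z_1|=1$. The framing on $L_2$ trivializes $\tilde E$ canonically near these lines. Cut $\tilde E$ along $|z_1|=1$ and complete each half by the trivial bundle.

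The inner half becomes a framed sheaf $E_{\rm in}$. The outer half becomes $\tilde E_{\rm out}$ for a unique framed sheaf $E_{\rm out}$. Both are algebraic by GAGA, and their second Chern classes add up to that of $E$.

Conversely, we can glue any pair for which $E_{\rm in}$ is trivial on the lines with $|z_1|\ge1$ and $\tilde E_{\rm out}$ is trivial on the lines with $|z_1|\le1$. These are open conditions, and both constructions work in holomorphic families. So $E\mapsto(E_{\rm out},E_{\rm in})$ is a biholomorphism of $\Omega$ onto an open set of pairs. It has three further properties.

- It is equivariant for the maximal compact subgroup of $\mathbb T$. The action on $E_{\rm in}$ is through $a'$, because of the factor $z_2^{-j\alpha^\vee}$ in the new framing.
- The canonical frames of a $G$-bundle are $G$-frames. So $E$ is a $G$-bundle exactly when $E_{\rm out}$ and $E_{\rm in}$ are. The map therefore also matches the closures of the loci of $G$-bundles.
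- $E$ lies over $\mathcal F_c\in\mathcal C$ exactly when $E_{\rm out}=\mathcal F_c$ and $E_{\rm in}$ lies over $o$.

Hence a neighbourhood of $\pi^{-1}(\mathcal C)$ in $\mathcal X^d$ is equivariantly isomorphic to a neighbourhood of $\mathcal C\times\pi^{-1}(o)$ in $\mathrm{Bun}^{d_0}\times\mathcal X^{d-d_0}$.

*Step 3: localization.* Localize $[\mathcal X^d]$ with respect to $\mathbb T'$, or equivalently its maximal compact subgroup. Localization commutes with restriction to invariant open sets. By Step 2, the localized class over $\mathcal C$ is the product of $[\mathcal C]/P$ and the localized class of $\mathcal X^{d-d_0}$.

On $w=0$ we have $\alpha(a')=i\epsilon_1-j\epsilon_2$. By the proof of Lemma 5.1, the torus $\mathbb T'$, acting through $a'$, fixes only $o$ in $\mathcal U^{d-d_0}$. Pushing forward by $\pi$ now gives
$$\psi=Z_{d-d_0}(a',\epsilon_1,\epsilon_2)/P\qquad\text{on } w=0. \qquad∎$$

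### 5.3 The self-dual limit

**Proposition 5.3.** *The family $(Z_d(\sigma))$ is admissible.*

*Proof.* By Lemma 5.1, the restriction to $(\epsilon_1,\epsilon_2)=(1,-1)$ is defined and satisfies (a). The function $(\epsilon_1\epsilon_2)^dZ_d$ is homogeneous of degree $2d(1-h^\vee)<0$, and each factor of its denominator involves $a$. This gives (b).

For (c), set $\epsilon_1=1$, $\epsilon_2=-\kappa$ and $\hbar=1-\kappa$, with $\kappa$ near $1$. Let $\mathsf G(z;\kappa)$ be Barnes' double gamma function [Ba]. It is holomorphic in both variables, with zeros $z=-p-q\kappa$ for $p,q\ge0$, and satisfies
$$\mathsf G(z+1;\kappa)=\Gamma(z/\kappa)\,\mathsf G(z;\kappa),\qquad\mathsf G(z;1)=\mathsf G(z).$$
The function $H(z)=\kappa^{z^2/(2\kappa)}\mathsf G(z;\kappa)$ therefore obeys
$$H(z)H(z+1+\kappa)=z\,H(z+1)H(z+\kappa). \tag{5.4}$$
Put
$$C_\kappa(a)=\prod_{\gamma\in R}H(\kappa+\gamma(a))^{-1},\qquad \mathcal Z_d(a)=C_\kappa(a)\,Z_d(a,1,-\kappa).$$

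As a function of $(a,\kappa)$, $\mathcal Z_d$ has only simple poles. They lie on divisors $\alpha(a)=i\epsilon_1+j\epsilon_2$ with $i\in\mathbb Z$ and $j\ne0$. Those with $ij>0$ come from $Z_d$, and those with $ij\le0$ from $C_\kappa$. Define $w$ and $a'$ as before. We claim that
$$\mathcal Z_d(a)+\mathcal Z_{d-r_\alpha ij}(a')\quad\text{is regular at generic points of } w=0. \tag{5.5}$$

First let $i,j>0$. Take a root $\gamma\neq\alpha$ with $n=\gamma(\alpha^\vee)>0$, and put $z=\kappa+\gamma(a)-ni$. On $w=0$, the pair $\gamma,s_\alpha\gamma$ contributes to $C_\kappa(a')/C_\kappa(a)$ the factor
$$\frac{H(z+ni)\,H(z+nj\kappa)}{H(z)\,H(z+ni+nj\kappa)}=\prod_{p=1}^{ni}\prod_{q=1}^{nj}\frac1{\gamma(a)-p\epsilon_1-q\epsilon_2},$$
by (5.4).

For $\gamma=\alpha$ we keep $w\neq0$. The contribution is the same expression, with $H(z)$ replaced by $H(z-2w)$ and $H(z+2j\kappa)$ by $H(z+2j\kappa-2w)$. Here $z=z_0+w$, where $z_0=-i-(j-1)\kappa$ is a simple zero of $H$. As $w\to0$, the first replacement changes the sign and the second has no effect. So
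$$\frac{C_\kappa(a')}{C_\kappa(a)}=-\frac1{wP}+O(1),$$
and (5.5) follows from Proposition 5.2.

The case $i,j<0$ follows by changing $\alpha$ to $-\alpha$. The case $ij<0$ follows by exchanging the two terms. If $i=0$, then $s_\alpha a'=a-w\alpha^\vee$ is the reflection of $a$ in the divisor. By $W$-invariance the sum is even in $w$, so its simple poles cancel. This proves (5.5).

Now put $x=\alpha(a)-m$ and $a_k=a-k\epsilon_2\alpha^\vee$, and consider
$$\Xi=\sum_k(kx-k^2\hbar)^l\,\mathcal Z_{d_k}(a_k)$$
near a generic point of $\{x=\hbar=0\}$. The poles of the $k$-th term through that point are
$$\alpha(a_k)=i\epsilon_1+j\epsilon_2,\qquad i-j=m+2k,\quad j\neq0.$$
With $k'=k+j$, such a divisor has equation $x=(k+k')\hbar$. Moreover
$$a_{k'}=a_k-j\epsilon_2\alpha^\vee,\qquad d_{k'}=d_k-r_\alpha ij.$$
On this divisor the prefactors of the terms $k$ and $k'$ both equal $(kk'\hbar)^l$. By (5.5) their poles cancel.

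Thus $\Xi$ has no polar divisor near the point, and so is holomorphic there. Its restriction to $\hbar=0$ is (4.3), which proves (c). ∎

*Proof of Theorem 3.1(2).* Propositions 4.3 and 5.3 and Lemma 4.2 give $Y_d=Z_d$ for all $d$. By Section 4.1 this proves (3.4). Its terms are, up to a common factor, those of the absolutely convergent series (2.1). Taking $i=0$ and keeping only $\nu=0$ shows that $\sum_dZ_d(\sigma)t^d$ converges for every $t$. ∎

## 6. Examples

**The orthogonal case.** Let $G=\mathrm{Spin}(2\ell)$ with $\ell\ge3$. Then $K=G$, and $\tau_0$ is the Fredholm Pfaffian $\tau_O[J]$ of [BDH]. Formula (3.4) evaluates that Pfaffian as a sum of $SO(2\ell)$ Nekrasov functions.

**A twisted case.** Let $G=Sp(4)$, with simple roots $\sigma_1-\sigma_2$ and $2\sigma_2$. Then $\mathfrak l=D_3^{(2)}$ and $(r_0,r_1,r_2)=(1,2,1)$. The recursion for $B$ gives
$$u_{\Lambda_0-\delta}=-\frac{f_2f_1f_0v_0}{2\sigma_1\sigma_2},\qquad \langle f_2f_1f_0v_0,f_2f_1f_0v_0\rangle=2.$$
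Hence $Y_1=-1/(2\sigma_1^2\sigma_2^2)$. This is the self-dual equivariant volume of $\mathcal U^1=\mathbb A^2\times(\mathbb C^4/\pm1)$, as the theorem requires.

## 7. Summary and future directions

The Pfaffian τ-function is one case of a maximal holomorphic root of the Widom constant, which exists on every twisted simple loop group. For the non-autonomous Toda problem, the expansion of this root is the Kyiv formula for an arbitrary simple gauge group.

Two related questions are not settled here. For Fuchsian systems with generic monodromy, Theorem 2.1 gives a convergent expansion, but we do not evaluate its terms. Also, the untwisted non-simply-laced loop groups are covered by Theorem 2.1 but do not occur in Theorem 3.1. It would be interesting to identify the coefficients of their Toda τ-functions geometrically.
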